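\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{a4wide,amssymb,mathtools,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\De}{\mathrm d}
\newcommand{\rP}{\mathrm P}
\newcommand{\rR}{\mathrm R}
\newcommand{\m}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\W}{\mathcal W_2}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Kinetic and classical Schr\"odinger problems]{Dimension-free equivalence of the kinetic\\ and the classical Schr\"odinger problems}
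\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the Schr\"odinger problem for the kinetic Langevin dynamics with the classical one. For every convex potential, every friction $\gamma$ and every horizon $T\ge1/\gamma$, the kinetic cost at time $T$ and the classical cost at time $T/\gamma$ agree up to a universal factor, even after half of the marginal entropies is subtracted from both. The comparison extends to all potentials with Hessian bounded below and to all horizons. It needs no functional inequality and no upper bound on the Hessian. In dual form, it bounds the correlations of the kinetic semigroup from above and from below by powers of the overdamped ones. We deduce that the kinetic entropic Talagrand inequality is equivalent to Talagrand's inequality, that it yields reverse hypercontractivity, and that the Helffer--Nier conjecture holds for semiconvex confining potentials. The main new tool is a dimension-free exact controllability estimate.
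\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

Suppose that a large cloud of independent particles is photographed twice, and that the pictures show distributions $\mu$ and $\nu$ far from equilibrium. Schr\"odinger \cite{Sch} asked how the cloud most probably moved in between. Sanov's theorem turns this into the minimisation of a relative entropy with respect to the law of one particle, under two marginal constraints \cite{Leo}. For a particle in a potential $U$ on $\R^d$ there are two standard models. The overdamped dynamics
\begin{equation}\label{over}
\De X_t=-\nabla U(X_t)\,\De t+\sqrt2\,\De B_t
\end{equation}
gives the classical Schr\"odinger problem. The Langevin dynamics with friction $\gamma>0$,
\begin{equation}\label{kin}
\De X_t=V_t\,\De t,\qquad \De V_t=-\nabla U(X_t)\,\De t-\gamma V_t\,\De t+\sqrt{2\gamma}\,\De B_t,
\end{equation}
gives the \emph{kinetic Schr\"odinger problem} of Chiarini, Conforti, Greco and Ren \cite{CCGR}.

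The first dynamics is elliptic and reversible. The second is neither, and classical estimates have had to be proved again for it one at a time. In \cite{CCGR}, turnpike estimates and an entropic Talagrand inequality are obtained when $0<\alpha\le\nabla^2U\le\beta$ and $\sqrt\beta-\sqrt\alpha\le\gamma$, with constants depending on $d,\alpha,\beta,\gamma$. The authors ask how far these hypotheses can be weakened. Behind this is a broader question: how much of the classical theory survives when inertia is added? We answer it by showing that the two variational problems are equivalent, with constants that depend neither on the dimension nor on the marginals.

\subsection*{Hypocoercivity and controllability}
The comparison has two halves. A lower bound on the kinetic cost says that it is expensive to keep the cloud away from equilibrium. This is a form of hypocoercivity \cite{VilH}. In $L^2$, sharp estimates follow from space-time Poincar\'e inequalities \cite{AAMN,CLW} and have been interpreted through lifts of \eqref{over} in \cite{EL}. In entropy, Lu \cite{Lu} obtained the sharp order of the rate for convex potentials under a logarithmic Sobolev inequality, by pairing the velocity with a Brenier map. Li and Lu then proved a space-time logarithmic Sobolev inequality and hypercontractivity \cite{LL1}. They also proved a kinetic evolution variational inequality, which gives entropy decay under semiconvexity and a compatible Talagrand inequality \cite{LL2}. Our lower bound builds on their idea.

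An upper bound says that the cloud can be steered \emph{exactly} onto a given distribution at a small price. The usual tools are heat kernel bounds and Harnack inequalities obtained by coupling \cite{GW,ACZ}; see also \cite{HaN}. In those couplings the control compensates a difference of forces, so its price depends on upper bounds for $\nabla^2U$. We use a different construction, which never compensates the force. To our knowledge, neither the resulting upper bound nor the two-sided comparison was previously known.

\subsection*{Organisation}
Sections \ref{sec:pb}--\ref{sec:cons} contain the setting, the two main theorems and their consequences. Section \ref{sec:pre} relates path measures to their marginal flows. The main results are proved in Section \ref{sec:proof}, first on a short time window and then for arbitrary horizons.

\subsection{The Schr\"odinger problems}\label{sec:pb}

\subsubsection{Assumptions}
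The following hypotheses are in force throughout.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} $U\in C^\infty(\R^d)$ is bounded below and $\int e^{-U}\De x=1$.
\item\label{H2} $\nabla^2U\ge-K\operatorname{Id}$ for some $K\ge0$.
\end{enumerate}
Let $\m_X=e^{-U}\De x$, let $\m_V$ be the standard Gaussian measure and put $\m=\m_X\otimes\m_V$. We write $\rR^o,\rR$ for the laws of the stationary solutions of \eqref{over}, \eqref{kin}, and $Q_t,P_t$ for the corresponding semigroups.

A probability measure on $\R^{2d}$ is usually denoted with a bar, as in $\bar\mu$, and then $\mu$ is its position marginal. With $\cH$ the relative entropy, set
\[
H(\mu)=\cH(\mu|\m_X),\qquad H_V(\bar\mu)=\cH(\bar\mu|\mu\otimes\m_V),\qquad H(\bar\mu)=\cH(\bar\mu|\m)=H(\mu)+H_V(\bar\mu).
\]
We call $\mu$, or $\bar\mu$, \emph{admissible} if its entropy $H$ is finite and $\int|x|^2\De\mu<\infty$. The letter $C$ and the symbols $\lesssim$, $\asymp$ refer to \emph{universal} constants, unless stated otherwise.

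\subsubsection{Costs and actions}
The classical problem and the two kinetic problems of \cite{CCGR} are
\begin{align}
\cC^o_T(\mu,\nu)&=\inf\{\cH(\rP|\rR^o):X_0\sim\mu,\ X_T\sim\nu\},\tag{SP}\\
\cC_T(\mu,\nu)&=\inf\{\cH(\rP|\rR):X_0\sim\mu,\ X_T\sim\nu\},\tag{KSP}\\
\cC^F_T(\bar\mu,\bar\nu)&=\inf\{\cH(\rP|\rR):(X_0,V_0)\sim\bar\mu,\ (X_T,V_T)\sim\bar\nu\},\tag{KFSP}
\end{align}
where $\rP$ ranges over path measures on $[0,T]$. Each cost is at least the average of the two marginal entropies, whatever the dynamics. We call the excess the \emph{action}:
\[
\cA^o_T=\cC^o_T-\tfrac12[H(\mu)+H(\nu)],\quad \cA_T=\cC_T-\tfrac12[H(\mu)+H(\nu)],\quad \cA^F_T=\cC^F_T-\tfrac12[H(\bar\mu)+H(\bar\nu)].
\]
For (SP) this is the familiar sum of a kinetic energy and a Fisher information \cite{CGP}. Comparing actions is much stronger than comparing costs, because the action can be arbitrarily small relative to the entropies.

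\subsection{Comparison of the entropic costs}

\begin{theorem}[Equivalence of the Schr\"odinger problems]\label{thm:main}
There is a universal constant $C\ge1$ with the following property. Grant \ref{H1} and \ref{H2}, let $\gamma,T>0$, and put
\begin{equation}\label{lambda}
\lambda=\max\{\gamma,\sqrt K,1/T\},\qquad \kappa=C\lambda/\gamma.
\end{equation}
Then, for all admissible $\mu,\nu$,
\begin{equation}\label{main}
\kappa^{-1}\,\cA^o_{T/\lambda}(\mu,\nu)\le\cA_T(\mu,\nu)\le\kappa\,\cA^o_{T/\lambda}(\mu,\nu).
\end{equation}
Moreover, for all admissible $\bar\mu,\bar\nu$,
\begin{equation}\label{mainF}
\kappa^{-1}\,\widetilde\cA\le\cA^F_T(\bar\mu,\bar\nu)\le\kappa\,\widetilde\cA,\qquad \widetilde\cA:=\cA^o_{T/\lambda}(\mu,\nu)+\tfrac12[H_V(\bar\mu)+H_V(\bar\nu)].
\end{equation}
\end{theorem}

If $\gamma^2\ge K$ and $\gamma T\ge1$, then $\lambda=\gamma$ and $\kappa$ is universal. For convex potentials every friction is allowed. Taking $\gamma=1/T$ then shows that a kinetic time $T$ is worth an overdamped time $T^2$, for all marginals at once.

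The dual statement involves only the semigroups. Let $\Pi f=\int f(\cdot,v)\,\m_V(\De v)$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_p$ refer to $\m$.

\begin{theorem}[Equivalence of correlations]\label{thm:dual}
With $\lambda,\kappa$ as in \eqref{lambda}, all $f,g\ge0$ on $\R^{2d}$ with $\|f\|_2=\|g\|_2=1$ satisfy
\begin{equation}\label{dual}
\langle\Pi f,Q_{T/\lambda}\Pi g\rangle^{\kappa}\le\langle f,P_Tg\rangle\le\langle\Pi f,Q_{T/\lambda}\Pi g\rangle^{1/\kappa}.
\end{equation}
\end{theorem}

Choosing normalised indicator functions gives upper and lower bounds for the probability that \eqref{kin} goes from one Borel set to another, in terms of \eqref{over} alone.

\subsection{Consequences}\label{sec:cons}

For convex potentials the kinetic cost is now known up to a universal factor.

\begin{corollary}[Size of the cost]\label{cor:size}
Let the marginals be admissible. The kinetic costs are finite for all $\gamma,T>0$. If $U$ is convex and $\gamma T\ge1$, then
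\[
\cC_T(\mu,\nu)\asymp H(\mu)+H(\nu)+\frac\gamma T\,\W^2(\mu,\nu),
\]
and the same holds for $\cC^F_T$ with $H(\bar\mu)+H(\bar\nu)$. If $\gamma T\le1$ and $KT^2\le1/4$, then
\[
\cC^F_T(\bar\mu,\bar\nu)\lesssim\frac{H(\bar\mu)+H(\bar\nu)}{\gamma T}+\frac{\W^2(\mu,\nu)}{\gamma T^3}.
\]
\end{corollary}

Next we identify exactly when an entropic Talagrand inequality of the kind proved in \cite{CCGR} holds. Say that $\m_X$ satisfies $T_2(\rho)$ if $\W^2(\mu,\m_X)\le2H(\mu)/\rho$ for all $\mu$.

\begin{corollary}[Talagrand inequality]\label{cor:tal}
Fix $\gamma,T>0$. There is $c<\infty$ such that
\begin{equation}\label{tal}
\cC^F_T(\bar\mu,\bar\nu)\le c\,[H(\bar\mu)+H(\bar\nu)]\qquad\text{for all }\bar\mu,\bar\nu
\end{equation}
if and only if $\m_X$ satisfies $T_2(\rho)$ for some $\rho>0$. The same is true for $\cC_T$. One may take $c=C\frac\lambda\gamma\big(1+\frac K\rho+\frac\lambda{\rho T}\big)$, and then $P_T$ is reverse hypercontractive:
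\[
\langle f,P_Tg\rangle\ge\|f\|_{1/c}\,\|g\|_{1/c}\qquad\text{for all }f,g\ge0.
\]
\end{corollary}

The link between inequalities like \eqref{tal} and reverse hypercontractivity comes from \cite{CR}. Our last corollary is spectral.

\begin{corollary}[Dissipation and compactness]\label{cor:spec}
For every $\psi\in L^2(\m)$,
\begin{equation}\label{form}
\kappa^{-1}\big(\|\psi\|_2^2-\|Q_{T/\lambda}\Pi\psi\|_2^2\big)\le\|\psi\|_2^2-\|P_T\psi\|_2^2\le\kappa\big(\|\psi\|_2^2-\|Q_{T/\lambda}\Pi\psi\|_2^2\big).
\end{equation}
Moreover, the following are equivalent:
\begin{enumerate}[label=(\alph*)]
\item the generator of $Q_t$ has compact resolvent in $L^2(\m_X)$;
\item $P_T$ is compact in $L^2(\m)$ for every $T>0$;
\item the generator of $P_t$ has compact resolvent in $L^2(\m)$.
\end{enumerate}
\end{corollary}

\begin{remark}
The equivalence of (a) and (c) was conjectured by Helffer and Nier \cite{HN} for general smooth potentials, and they proved that (c) implies (a). The converse has been studied under growth conditions on the derivatives of $U$ and for classes of polynomials; see \cite{HN,Li,BNV}. Corollary \ref{cor:spec} proves it under \ref{H1} and \ref{H2}. For convex $U$ with spectral gap $\rho$, taking $\gamma=1/T=\sqrt\rho$ in \eqref{form} recovers the rate of order $\sqrt\rho$ from \cite{CLW}.
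\end{remark}

\begin{remark}
We make no attempt to optimise $C$, so the theorems give orders of magnitude and not exact exponents. We say nothing about potentials whose Hessian is unbounded below. The entropic turnpike of \cite{CCGR} is recovered in Remark \ref{rem:turnpike}, but its Fisher information bound is not.
\end{remark}

\paragraph{\bf Proof strategy}
On a short window we compare both actions with an explicit quantity, built from $\W$ and from the entropy lost in one step of the scheme of \cite{JKO}. Longer horizons follow by concatenation.

For the lower bound, we observe the process at a random time and test its momentum balance against a Brenier map. Averaging over time loses some entropy. The loss disappears when we take many independent copies, as in Gozlan's use of Sanov's theorem \cite{Goz}. No second derivative of $\W$ is needed.

For the upper bound, we attach each particle by a spring of stiffness $k$ to a random anchor near its destination. This is the construction behind the proximal sampler \cite{LST,CCSW}. Given the anchor, the potential is strongly convex, and with friction of order $\sqrt k$ the particle relaxes in time of order $k^{-1/2}$. The control pays only for the spring force \emph{averaged over the hidden anchor}, which is bounded by an entropy and not by the dimension. Letting $k$ grow geometrically, we reach the target exactly, in finite time and at finite cost.

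\section{Preliminaries}\label{sec:pre}

\subsection{On the assumptions}
We write the generator of \eqref{kin} as
\[
L=\cB+\gamma\cL,\qquad\cB=v\cdot\nabla_x-\nabla U\cdot\nabla_v,\qquad\cL=\Delta_v-v\cdot\nabla_v,
\]
and put $D=\nabla_v$. We use the following standard facts. The energy $\mathsf E=U-\inf U+|v|^2/2$ satisfies $L\mathsf E\le\gamma d$, so \eqref{kin} does not explode. The function $P_tg(z)$ is jointly continuous for $g\in C_b$, and smooth for $t>0$ by H\"ormander's theorem. The time reversal of $\rR$ has generator $-\cB+\gamma\cL$, and becomes $\rR$ again when velocities are flipped.

To treat \eqref{over} at the same time, we use there the convention $\cB=0$, $\gamma=1$, $\cL=\Delta-\nabla U\cdot\nabla$ and $D=\nabla$. Finally, $\nabla^2U\ge\rho\operatorname{Id}$ with $\rho>0$ implies $T_2(\rho)$ \cite{OV}.

\subsection{The action of a path measure}
Let $\rP$ be a path measure on $[0,T]$ with $\cH(\rP|\rR)<\infty$ and marginals $\eta_t$. Put
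\[
A(\rP)=\cH(\rP|\rR)-\tfrac12[H(\eta_0)+H(\eta_T)].
\]
Since $\cH(\rP|\rR)\ge H(\eta_t)$ for every $t$, we have $A(\rP)\ge\frac12|H(\eta_0)-H(\eta_T)|$. If $\rP$ is the uncontrolled dynamics started from $\eta_0$, then $A(\rP)=\frac12[H(\eta_0)-H(\eta_T)]$.

The chain rule for entropy and the Markov property of $\rR$ give
\begin{equation}\label{super}
A(\rP)\ge A(\rP_{[0,t]})+A(\rP_{[t,T]}),\qquad\text{and hence}\qquad|H(\eta_s)-H(\eta_t)|\le2A(\rP).
\end{equation}
The first inequality is an equality when past and future are conditionally independent at time $t$. Gluing path measures in this way gives
\begin{equation}\label{sub}
\cA^F_{s+t}(\bar\mu,\bar\nu)\le\cA^F_s(\bar\mu,\bar\zeta)+\cA^F_t(\bar\zeta,\bar\nu).
\end{equation}

We also use the forward cost $\cF_T(\bar\mu,\bar\nu)=\cC^F_T(\bar\mu,\bar\nu)-H(\bar\mu)$. It satisfies \eqref{sub} as well, and $\cA^F_T=\cF_T+\frac12[H(\bar\mu)-H(\bar\nu)]$. It is convex and lower semicontinuous in $\bar\nu$. By the Gibbs variational principle its Legendre transform is $\psi\mapsto\int\log P_Te^\psi\,\De\bar\mu$. Therefore
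\begin{equation}\label{Fdual}
\cF_T(\bar\mu,\bar\nu)=\sup_{\psi\in C_b}\Big\{\int\psi\,\De\bar\nu-\int\log P_Te^\psi\,\De\bar\mu\Big\}.
\end{equation}
In particular, $\cF_T(\bar\mu,\bar\nu)$ is jointly lower semicontinuous in $(T,\bar\nu)$. Everything in this subsection applies to \eqref{over} too.

\subsection{A static HWI inequality}
When $V$ is a standard Gaussian independent of $X$, the next lemma is a weak form of the HWI inequality \cite{OV}. The treatment of the velocity term follows the stress estimate of \cite{Lu}. In this lemma only, $K$ may be negative.

\begin{lemma}\label{lem:hwi}
Let $(X,V)$ have an admissible law $\bar\mu$. Assume that, for some $B\ge0$,
\begin{equation}\label{hwihyp}
\E\big[\nabla U(X)\cdot\nabla\phi(X)-V\cdot\nabla^2\phi(X)V\big]\le B\,\|\nabla\phi\|_{L^2(\mu)}\qquad\text{for all }\phi\in C_c^\infty(\R^d).
\end{equation}
Then every admissible $\zeta$ satisfies
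\[
H(\mu)-H(\zeta)\le2H_V(\bar\mu)+B\,\W(\mu,\zeta)+\tfrac K2\W^2(\mu,\zeta).
\]
\end{lemma}

\begin{proof}
Conditioning $\zeta$ on large balls, we may assume that it has compact support. Let $p,q$ be the Lebesgue densities of $\mu,\zeta$. By admissibility and \ref{H1}, both $U$ and $\log p$ are in $L^1(\mu)$, and likewise for $\zeta$. Also $\E|V|^2<\infty$.

Let $\nabla\varphi$ be the Brenier map from $\mu$ to $\zeta$, with $\varphi$ convex and globally Lipschitz, and let $M$ be the Alexandrov Hessian of $\varphi$. The Monge--Amp\`ere equation $p=q(\nabla\varphi)\det M$ holds $\mu$-a.e.\ \cite[Theorem 4.8]{VilT}. Let $\varphi_\eps$ be a mollification of $\varphi$ and put $\xi_\eps=x-\nabla\varphi_\eps$. Then $\nabla\varphi_\eps\to\nabla\varphi$ boundedly and $\nabla^2\varphi_\eps\to M$, almost everywhere.

Take a smooth concave nondecreasing function $\Theta$ with $\Theta(s)=s$ for $s\le1$, and constant for large $s$. The function
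\[
\phi=r\,\Theta\big(r^{-1}(|x|^2/2-\varphi_\eps)\big)
\]
is constant outside a compact set, so \eqref{hwihyp} applies to it. We have $\nabla\phi=\Theta'\xi_\eps$ and $\nabla^2\phi\le\Theta'(\operatorname{Id}-\nabla^2\varphi_\eps)$, with $0\le\Theta'\le1$. Semiconvexity gives $\nabla U\cdot\xi_\eps\ge U-U(\nabla\varphi_\eps)-\frac K2|\xi_\eps|^2$. Hence
\[
\E\Big[\Theta'\Big(U(X)-U(\nabla\varphi_\eps(X))-\tfrac K2|\xi_\eps(X)|^2-|V|^2+V\cdot\nabla^2\varphi_\eps(X)V\Big)\Big]\le B\|\xi_\eps\|_{L^2(\mu)}.
\]
Let $r\to\infty$ and $\eps\to0$. We use Fatou's lemma for the last term on the left, which is nonnegative, and dominated convergence for the others. With $w=\W(\mu,\zeta)$, this gives
\[
\int U\,\De\mu-\int U\,\De\zeta\le\E[V\cdot(\operatorname{Id}-M(X))V]+Bw+\tfrac K2w^2.
\]
Since $\int e^{v\cdot(\operatorname{Id}-M)v/2}\,\De\m_V=(\det M)^{-1/2}$, the entropy inequality, applied conditionally on $X$, yields
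\[
\E[V\cdot(\operatorname{Id}-M(X))V]\le2H_V(\bar\mu)-\E\log\det M(X)=2H_V(\bar\mu)+\int q\log q-\int p\log p.
\]
Combining the last two displays proves the lemma.
\end{proof}

\subsection{From path measures to marginal flows, and back}
For a flow $(\eta_t)_{t\in[0,T]}$, we write $\iint$ for integration against $\eta_t\,\De t$ and $\|\cdot\|$ for the associated $L^2$ norm. A \emph{test function} is smooth and compactly supported in space and in $t\in(0,T)$. The first lemma uses both directions of time, in the spirit of F\"ollmer \cite{Fol}.

\begin{lemma}\label{lem:flow}
For either dynamics, let $\rP$ have finite entropy, marginals $\eta_t$, position marginals $\mu_t$ and action $A$. There are vector fields $a,\beta$ with $\|a\|^2\le4\gamma A$ and $\|\beta\|^2\le4A/\gamma$ such that, for all test functions,
\begin{equation}\label{weak}
\iint\big[(\partial_t+\cB)\phi+a\cdot D\phi\big]=0,\qquad\iint\big[\cL\phi+\beta\cdot D\phi\big]=0.
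\end{equation}
Moreover, $\W^2(\mu_s,\mu_t)\le4TA/\gamma$ for all $s,t$. In the kinetic case, $u_t=\E[V_t|X_t=\cdot\,]$ satisfies
\begin{equation}\label{velo}
\int_0^T\|u_t\|^2_{L^2(\mu_t)}\,\De t\le2\int_0^TH_V(\eta_t)\,\De t\le4A/\gamma.
\end{equation}
\end{lemma}

\begin{proof}
By It\^o's formula, $\exp\big(-\int_0^T[(\partial_t+L)\phi+\gamma|D\phi|^2]\,\De t\big)$ has expectation one under the reference dynamics, from every starting point. Apply the entropy inequality conditionally on the initial point, and then do the same for the reversed process. We obtain
\begin{align*}
-\iint\big[(\partial_t+\cB+\gamma\cL)\phi+\gamma|D\phi|^2\big]&\le\cH(\rP|\rR)-H(\eta_0),\\
-\iint\big[(-\partial_t-\cB+\gamma\cL)\phi+\gamma|D\phi|^2\big]&\le\cH(\rP|\rR)-H(\eta_T).
\end{align*}
Add the two inequalities, once as they stand and once with $-\phi$ in the first. This gives
\[
-\gamma\iint\cL\phi-\gamma\|D\phi\|^2\le A,\qquad\iint(\partial_t+\cB)\phi-\gamma\|D\phi\|^2\le A.
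\]
Rescaling $\phi$ and using the Riesz representation theorem yields $\beta$ and $a$.

In the kinetic case, disintegrate the second identity in \eqref{weak} with respect to $(t,x)$, using a countable dense set of functions of $v$. For almost every $(t,x)$, the conditional law $\sigma$ of the velocity satisfies
\[
-\int\cL\phi\,\De\sigma\le B\|\nabla\phi\|_{L^2(\sigma)}\quad\text{for all }\phi\in C^\infty_c(\R^d),\qquad B=\|\beta(t,x,\cdot)\|_{L^2(\sigma)}.
\]
Apply Lemma \ref{lem:hwi} to $\sigma\otimes\m_V$, with the Gaussian potential, $K=-1$ and $\zeta=\m_V$. It gives $\cH(\sigma|\m_V)\le\sup_w(Bw-w^2/2)=B^2/2$. Since $|\int v\,\De\sigma|^2\le2\cH(\sigma|\m_V)$, we get \eqref{velo}.

Finally, $\mu_t$ solves the continuity equation with velocity $u_t$ in the kinetic case and $a$ in the overdamped case. The bound on $\W$ follows from the superposition principle \cite[Theorem 8.2.1]{AGS}.
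\end{proof}

\begin{lemma}\label{lem:verif}
Let $(\eta_t)_{t\in[0,T]}$ be a weakly continuous flow of probability measures on $\R^{2d}$ with $H(\eta_0)<\infty$. If $|\iint(\partial_t+L)\phi|\le M\|\nabla_v\phi\|$ for all test functions, then $\cF_T(\eta_0,\eta_T)\le M^2/(4\gamma)$.
\end{lemma}

\begin{proof}
There is $b$ with $\|b\|\le M$ and $\iint(\partial_t+L+b\cdot\nabla_v)\phi=0$ for all test functions. Given $\psi\in C_b$, the function $\psi_t=\log P_{T-t}e^\psi$ is bounded and continuous. For $t<T$ it is smooth and solves $(\partial_t+L)\psi_t=-\gamma|\nabla_v\psi_t|^2$.

Let $\chi$ be a smooth cutoff equal to $1$ near $0$, and put $\chi_n=\chi(|x|/n)\,\chi(\mathsf E/n)$. This function has compact support, on which $|v|\lesssim\sqrt n$. Since $\cB\mathsf E=0$, both $\cB\chi_n$ and $\nabla_v\chi_n$ tend to zero uniformly, while $\cL\chi_n\to0$ boundedly. Completing the square gives
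\[
(\partial_t+L+b\cdot\nabla_v)(\chi_n^2\psi_t)\le\frac1{4\gamma}|\chi_nb+4\gamma\nabla_v\chi_n|^2+\psi_t\,(L+b\cdot\nabla_v)\chi_n^2.
\]
Integrate along the flow on $[0,t]$, then let $n\to\infty$ and $t\uparrow T$. The result is $\int\psi\,\De\eta_T-\int\psi_0\,\De\eta_0\le M^2/(4\gamma)$, and \eqref{Fdual} concludes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

For admissible $\mu,\nu$ and $\tau>0$ define
\[
\cD_\tau(\mu)=\sup_{\zeta}\Big\{H(\mu)-H(\zeta)-\frac{\W^2(\mu,\zeta)}{2\tau}\Big\},\qquad\cS_\tau(\mu,\nu)=\frac{\W^2(\mu,\nu)}\tau+\cD_\tau(\mu)+\cD_\tau(\nu),
\]
where $\zeta$ ranges over admissible measures. Note that $0\le\cD_\tau\le H$. In the next two subsections we work on a time window of length $h$ and assume
\begin{equation}\label{window}
\gamma h\le1,\qquad h^2\le\tau\le5h^2,\qquad K\tau\le1/4.
\end{equation}

\subsection{The lower bound on a short window}

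\begin{prop}\label{prop:low}
Under \eqref{window}, all admissible $\bar\mu,\bar\nu$ satisfy
\[
\gamma h\,\big[\cS_\tau(\mu,\nu)+H_V(\bar\mu)+H_V(\bar\nu)\big]\lesssim\cA^F_h(\bar\mu,\bar\nu).
\]
\end{prop}

\begin{proof}
Let $\rP$ join $\bar\mu$ to $\bar\nu$ with finite entropy and marginals $\eta_t$. Put $\hat A=A(\rP)/(\gamma h)$, so that $A(\rP)\le\hat A$. Lemma \ref{lem:flow} and \eqref{window} give
\begin{equation}\label{hat}
\|a\|^2\le\frac{4\hat A}h,\qquad\int_0^h\|u_t\|^2_{L^2(\mu_t)}\De t\le2\int_0^hH_V(\eta_t)\,\De t\le4h\hat A,\qquad\W^2(\mu_s,\mu_t)\le4h^2\hat A.
\end{equation}
Fix an admissible $\zeta$, and write $w=\W(\mu,\zeta)$ and $\hat w=w+2h\hat A^{1/2}$.

\emph{Step 1: a random time.} Let $\theta(t)=\frac2h\sin^2(\pi t/h)$. This is a probability density on $[0,h]$ with $\theta\le2/h$ and $(\theta')^2/\theta\le8\pi^2/h^3$. Put $\eta^\theta=\int\theta(t)\eta_t\,\De t$, with position marginal $\mu^\theta$. By convexity and \eqref{hat}, the measure $\eta^\theta$ is admissible, $H_V(\eta^\theta)\le4\hat A$ and $\W(\mu^\theta,\zeta)\le\hat w$.

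For $\phi\in C_c^\infty(\R^d)$, insert $\theta(t)\,v\cdot\nabla\phi(x)$ in the first identity of \eqref{weak}. This is allowed after a cutoff, because $\iint|v|^2<\infty$ and $\theta,\theta'$ vanish at both endpoints. We get
\[
\int\big[\nabla U\cdot\nabla\phi-v\cdot\nabla^2\phi\,v\big]\De\eta^\theta=\iint(\theta'u_t+\theta a)\cdot\nabla\phi\le\frac{21\hat A^{1/2}}h\,\|\nabla\phi\|_{L^2(\mu^\theta)}.
\]
The last step is the Cauchy--Schwarz inequality with \eqref{hat} and $\pi\sqrt{32}+\sqrt8<21$. Lemma \ref{lem:hwi} now yields
\begin{equation}\label{avg}
H(\eta^\theta)-H(\zeta)\le12\hat A+21\hat A^{1/2}\hat w/h+\tfrac K2\hat w^2.
\end{equation}

\emph{Step 2: many particles.} Apply \eqref{avg} in $\R^{Nd}$ to the potential $\sum_iU(x_i)$, the path measure $\rP^{\otimes N}$ and the measure $\zeta^{\otimes N}$. The right-hand side and $H(\zeta)$ are multiplied by $N$, and $\eta^\theta$ becomes $\eta^{(N)}=\int\theta(t)\eta_t^{\otimes N}\De t$. We claim that
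\begin{equation}\label{sanov}
\liminf_{N\to\infty}\frac1N\cH(\eta^{(N)}|\m^{\otimes N})\ge H_*:=H(\bar\mu)-2A(\rP).
\end{equation}
Assume $H_*>\eps>0$. By \eqref{super}, the weakly compact curve $\{\eta_t\}$ lies in the open set $\{H>H_*-\eps\}$. It therefore has a closed neighbourhood $F$ inside that set. Let $G_N$ be the event that the empirical measure of the $N$ particles belongs to $F$. The law of large numbers gives $\eta^{(N)}(G_N)\to1$. Sanov's theorem \cite[Theorem 6.2.10]{DZ} gives $\m^{\otimes N}(G_N)\le e^{-N(H_*-\eps-o(1))}$. Then \eqref{sanov} follows from
\[
\cH(\eta^{(N)}|\m^{\otimes N})\ge-\eta^{(N)}(G_N)\log\m^{\otimes N}(G_N)-\log2.
\]

\emph{Step 3: conclusion.} We have shown that \eqref{avg} holds with $H_*$ in place of $H(\eta^\theta)$. By \eqref{window},
\[
\tfrac K2\hat w^2\le\frac{w^2}{4\tau}+\hat A,\qquad\frac{21\hat A^{1/2}w}h\le\frac{w^2}{4\tau}+C\hat A.
\]
Hence $H(\bar\mu)-H(\zeta)-w^2/(2\tau)\lesssim\hat A$. Taking the supremum over $\zeta$ gives $H_V(\bar\mu)+\cD_\tau(\mu)\lesssim\hat A$. The same argument applies to $\bar\nu$, and \eqref{hat} controls $\W^2(\mu,\nu)/\tau$.
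\end{proof}

The upper bound uses the following special case, which is due to Lu \cite{Lu} under additional growth assumptions.

\begin{corollary}\label{cor:decay}
There is a universal integer $n_0$ such that, if $\nabla^2U\ge2\gamma^2\operatorname{Id}$, then $H(\bar\mu P_{n_0/\gamma})\le H(\bar\mu)/136$ for every admissible $\bar\mu$.
\end{corollary}

\begin{proof}
Take $K=0$, $h=1/\gamma$ and $\tau=h^2$. The inequality $T_2(2\gamma^2)$ and the choice $\zeta=\m_X$ give $\cD_\tau(\mu)\ge H(\mu)/2$. Applying Proposition \ref{prop:low} to the uncontrolled dynamics, we find $H(\bar\mu)\lesssim H(\bar\mu)-H(\bar\mu P_h)$. So each window contracts the entropy by a universal factor, and we iterate.
\end{proof}

\subsection{Exact controllability and the upper bound}

\begin{prop}\label{prop:steer}
Assume \eqref{window}. Let $\zeta$ be admissible and let $B\ge0$ be such that
\begin{equation}\label{slope}
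H(\zeta)-H(\sigma)\le B\,\W(\zeta,\sigma)+\tau^{-1}\W^2(\zeta,\sigma)\qquad\text{for all admissible }\sigma.
\end{equation}
Then every admissible $\bar\mu$ satisfies
\[
\gamma h\,\cA^F_{h/2}(\bar\mu,\zeta\otimes\m_V)\lesssim[H(\bar\mu)-H(\zeta)]_++\tau^{-1}\W^2(\mu,\zeta)+\tau B^2.
\]
\end{prop}

\begin{proof}
Let $\Gamma\ge4n_0/h$ and $k=4\Gamma^2$. By \eqref{window}, we have $\Gamma\ge\gamma$, $k\ge2K$ and $k\tau\ge8$. Let $N_k$ be the centred Gaussian law with covariance $k^{-1}\operatorname{Id}$. For $y\in\R^d$ put
\[
\m_X^y\propto e^{-U(x)-k|x-y|^2/2}\,\De x,\qquad\m^y=\m_X^y\otimes\m_V.
\]
The potential of $\m_X^y$ has Hessian at least $k/2=2\Gamma^2$. Hence
\begin{equation}\label{T2y}
\W^2(\sigma,\m_X^y)\le\tfrac4k\,\cH(\sigma|\m_X^y)\qquad\text{for all }\sigma.
\end{equation}
If $X\sim\m_X$ and $Y-X\sim N_k$ is independent of $X$, then $\m_X^y$ is the law of $X$ given $Y=y$.

\emph{Step 1: the smoothed target.} Define
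\[
\ell_k=\cH(\zeta*N_k|\m_X*N_k),\qquad\delta_k=H(\zeta)-\ell_k,\qquad\zeta_k=\int\m_X^y\,(\zeta*N_k)(\De y).
\]
Let $X\sim\zeta$, let $Y-X\sim N_k$ be independent of $X$, and let $\zeta^y$ be the law of $X$ given $Y=y$. The chain rule gives $\delta_k=\E\,\cH(\zeta^Y|\m_X^Y)\ge0$. So $\W^2(\zeta,\zeta_k)\le4\delta_k/k$, by \eqref{T2y} and the convexity of $\W^2$. Data processing gives $H(\zeta_k)\le\ell_k$. Using \eqref{slope} with $\sigma=\zeta_k$, we find $\delta_k\le2B\sqrt{\delta_k/k}+\delta_k/2$. Therefore
\begin{equation}\label{delta}
\delta_k\le16B^2/k,\qquad\W(\zeta,\zeta_k)\le8B/k.
\end{equation}

\emph{Step 2: one stage.} Let $(X_0,V_0)\sim\bar\mu$, and let $S$ be the Brenier map from $\mu$ to $\zeta$. The anchor is $Y=S(X_0)+G$, where $G\sim N_k$ is independent of $(X_0,V_0)$. Thus $Y\sim\zeta*N_k$. For $0\le t\le t_*:=n_0/\Gamma$, run the auxiliary dynamics
\[
\De X_t=V_t\,\De t,\qquad\De V_t=\big[-\nabla U(X_t)+k(Y-X_t)-\Gamma V_t\big]\De t+\sqrt{2\Gamma}\,\De B_t.
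\]
Let $\eta_t$ be the law of $(X_t,V_t)$, with position marginal $\mu_t$, and let $\eta_t^y$ be its law given $Y=y$. Put
\[
e_t=\E\,\cH(\eta_t^Y|\m^Y),\qquad J_t=\E\,\cH\big(\operatorname{Law}(Y-X_t\,|\,X_t,V_t)\,\big|\,N_k\big).
\]
Consider the entropy of the law of $(X_t,V_t,Y-X_t)$ relative to $\m\otimes N_k$. Computing it by conditioning either on $(X_t,V_t)$ or on $Y$, we obtain
\begin{equation}\label{chain}
H(\eta_t)+J_t=\ell_k+e_t.
\end{equation}
Since $J_0=\frac k2\W^2(\mu,\zeta)$, it follows that
\[
e_0=\cE_k(\bar\mu):=H(\bar\mu)+\tfrac k2\W^2(\mu,\zeta)-\ell_k.
\]
Given $Y=y$, the auxiliary process is a Langevin dynamics with friction $\Gamma$ and invariant measure $\m^y$. So $e_t\le e_0$, and Corollary \ref{cor:decay} gives $e_{t_*}\le e_0/136$. By \eqref{T2y}, $\W^2(\mu_t,\zeta_k)\le4e_t/k$. Together with \eqref{delta}, this gives
\begin{equation}\label{dist}
k\,\W^2(\mu_t,\zeta)\le8e_t+128B^2/k.
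\end{equation}
Also, $H(\eta_t)\le H(\zeta)+e_t$ by \eqref{chain}. Thus $\eta_{t_*}$ is admissible, and
\begin{equation}\label{rec}
\cE_{4k}(\eta_{t_*})\le e_{t_*}+\delta_{4k}+2k\,\W^2(\mu_{t_*},\zeta)\le17e_{t_*}+\frac{260B^2}k\le\frac18\cE_k(\bar\mu)+\frac{260B^2}k.
\end{equation}

\emph{Step 3: the price of one stage.} We now view $(\eta_t)$ as a controlled flow for the original dynamics \eqref{kin}. By It\^o's formula, every test function $\phi(t,x,v)$ satisfies
\[
\iint(\partial_t+L)\phi=-\iint b\cdot\nabla_v\phi-(\Gamma-\gamma)\iint\cL\phi,\qquad b(t,X_t,V_t)=k\,\E[Y-X_t\,|\,X_t,V_t].
\]
Any law $\sigma$ satisfies $|\int y\,\De\sigma|^2\le\frac2k\cH(\sigma|N_k)$. Hence $\int|b|^2\De\eta_t\le2kJ_t$. By \eqref{chain}, \eqref{slope} and \eqref{dist},
\[
J_t\le e_t+H(\zeta)-H(\mu_t)\lesssim e_0+B^2/k.
\]
Therefore $\|b\|^2\lesssim\Gamma\,(e_0+B^2/k)$.

For the friction term, apply Lemma \ref{lem:flow} to the auxiliary process given $Y=y$. Relative to its own stationary version, its action is at most $\frac12\cH(\eta_0^y|\m^y)$. Integrating over $y$ with the Cauchy--Schwarz inequality gives $|\iint\cL\phi|\le\sqrt{2e_0/\Gamma}\,\|\nabla_v\phi\|$. Lemma \ref{lem:verif} now yields
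\begin{equation}\label{price}
\cF_{t_*}(\bar\mu,\eta_{t_*})\lesssim\frac\Gamma\gamma\Big(\cE_k(\bar\mu)+\frac{B^2}k\Big).
\end{equation}

\emph{Step 4: infinitely many stages.} Let $\Gamma_j=2^j\cdot4n_0/h$ and $k_j=4\Gamma_j^2=4^jk_0$. Starting from $\bar\mu_0=\bar\mu$, let $\bar\mu_{j+1}$ be the outcome of one stage with parameter $\Gamma_j$ started from $\bar\mu_j$. The durations add up to $\sum_jn_0/\Gamma_j=h/2$.

Put $\cE^j=\cE_{k_j}(\bar\mu_j)$. By \eqref{rec}, $4^{j+1}\cE^{j+1}\le\frac12\,4^j\cE^j+1040B^2/k_0$, and so
\[
\cE^j\lesssim4^{-j}(\cE^0+B^2/k_0).
\]
In particular, $\W(\mu_j,\zeta)\to0$ by \eqref{dist}, and $\limsup_jH(\bar\mu_j)\le H(\zeta)$. Entropy has compact sublevel sets, and $\zeta\otimes\m_V$ is the only measure with position marginal $\zeta$ and entropy at most $H(\zeta)$. Hence $\bar\mu_j\to\zeta\otimes\m_V$ weakly. Summing \eqref{price}, and using the subadditivity and lower semicontinuity of $\cF$, we obtain
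\[
\cF_{h/2}(\bar\mu,\zeta\otimes\m_V)\lesssim\sum_{j\ge0}\frac{2^j}{\gamma h}\,4^{-j}\Big(\cE^0+\frac{B^2}{k_0}\Big)\lesssim\frac1{\gamma h}\Big(\cE^0+\frac{B^2}{k_0}\Big).
\]
Finally, $k_0\asymp1/\tau$ and $\cE^0=H(\bar\mu)-H(\zeta)+\delta_{k_0}+\frac{k_0}2\W^2(\mu,\zeta)$. The claim follows from \eqref{delta} and from $\cA^F_{h/2}=\cF_{h/2}+\frac12[H(\bar\mu)-H(\zeta)]$.
\end{proof}

\begin{prop}\label{prop:up}
Under \eqref{window}, all admissible $\bar\mu,\bar\nu$ satisfy
\[
\gamma h\,\cA^F_h(\bar\mu,\bar\nu)\lesssim\cS_\tau(\mu,\nu)+H_V(\bar\mu)+H_V(\bar\nu).
\]
\end{prop}

\begin{proof}
By compactness of entropy sublevel sets, $H(\cdot)+\tau^{-1}\W^2(\mu,\cdot)$ has a minimiser $\zeta$. Put $w=\W(\mu,\zeta)$. Minimality and the triangle inequality give \eqref{slope} with $B=2w/\tau$. They also give $w^2/\tau\le H(\mu)-H(\zeta)$, while $H(\mu)-H(\zeta)\le\cD_\tau(\mu)+w^2/(2\tau)$ by definition. Therefore
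\[
w^2/\tau\le H(\mu)-H(\zeta)\le2\cD_\tau(\mu),\qquad\tau B^2\le8\cD_\tau(\mu).
\]
It follows that $\W^2(\nu,\zeta)/\tau\lesssim\cS_\tau(\mu,\nu)$, and that
\[
H(\nu)-H(\zeta)\le\cD_\tau(\nu)+\frac{\W^2(\nu,\zeta)}{2\tau}\lesssim\cS_\tau(\mu,\nu).
\]
Apply Proposition \ref{prop:steer} to $\bar\mu$, and to the image $\bar\nu^\flat$ of $\bar\nu$ under $v\mapsto-v$. Time reversal gives $\cA^F_{h/2}(\bar\nu^\flat,\zeta\otimes\m_V)=\cA^F_{h/2}(\zeta\otimes\m_V,\bar\nu)$, and \eqref{sub} concludes the proof.
\end{proof}

\subsection{The classical action on a short window}

\begin{prop}\label{prop:class}
If $K\tau\le1/4$, then $\cA^o_\tau(\mu,\nu)\asymp\cS_\tau(\mu,\nu)$ for all admissible $\mu,\nu$.
\end{prop}

\begin{proof}
Let $\rP$ join $\mu$ to $\nu$ with finite entropy and action $A$. By Lemma \ref{lem:flow}, $\W^2(\mu_s,\mu_t)\le4\tau A$. The same lemma provides a time $t$ at which $\mu_t\otimes\m_V$ satisfies \eqref{hwihyp} with $B^2\le4A/\tau$. For admissible $\zeta$, put $\hat w=\W(\mu,\zeta)+2\sqrt{\tau A}$. Lemma \ref{lem:hwi} and \eqref{super} give
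\[
H(\mu)-H(\zeta)\le2A+2\sqrt{A/\tau}\,\hat w+\tfrac K2\hat w^2\le CA+\frac{\W^2(\mu,\zeta)}{2\tau}.
\]
So $\cD_\tau(\mu)\lesssim A$, and likewise for $\nu$. This proves $\cS_\tau\lesssim\cA^o_\tau$.

For the converse, let $\zeta=\nu Q_{\tau/2}$ and $\Delta=H(\nu)-H(\zeta)$. The uncontrolled dynamics from $\nu$ to $\zeta$ has action $\Delta/2$. By reversibility, $\cA^o_{\tau/2}(\zeta,\nu)\le\Delta/2$. By Lemma \ref{lem:flow}, $\W^2(\nu,\zeta)\le\tau\Delta$. Hence $\Delta\le\cD_\tau(\nu)+\Delta/2$, that is,
\begin{equation}\label{drop}
H(\nu)-H(\nu Q_{\tau/2})\le2\cD_\tau(\nu).
\end{equation}
Under \ref{H2}, Wang's log-Harnack inequality \cite{Wang} states that, for bounded $\psi$,
\[
Q_s\psi(y)\le\log Q_se^\psi(x)+\frac{K|x-y|^2}{2(1-e^{-2Ks})},
\]
where the last term is read as $|x-y|^2/(4s)$ if $K=0$. For $s=\tau/2$ this term is at most $|x-y|^2/\tau$. Integrating against an optimal coupling of $\mu$ and $\nu$ and using \eqref{Fdual}, we get
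\[
\cA^o_{\tau/2}(\mu,\zeta)\le\tau^{-1}\W^2(\mu,\nu)+\tfrac12[H(\mu)-H(\zeta)].
\]
Moreover, $H(\mu)-H(\zeta)\le\cD_\tau(\mu)+\tau^{-1}\W^2(\mu,\nu)+\Delta$. Now \eqref{drop} and \eqref{sub} give $\cA^o_\tau\lesssim\cS_\tau$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:dual}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $n=\lceil4\lambda T\rceil$, $h=T/n$ and $\tau=h/\lambda$. Since $\lambda T\ge1$, we have $\frac15\le\lambda h\le\frac14$. So \eqref{window} holds, $\gamma h\asymp\gamma/\lambda$ and $n\tau=T/\lambda$. By Propositions \ref{prop:low}, \ref{prop:up} and \ref{prop:class}, any admissible $\bar\sigma,\bar\sigma'$ satisfy
\begin{equation}\label{onestep}
\frac\gamma\lambda\,\Sigma\lesssim\cA^F_h(\bar\sigma,\bar\sigma')\lesssim\frac\lambda\gamma\,\Sigma,\qquad\Sigma=\cA^o_\tau(\sigma,\sigma')+H_V(\bar\sigma)+H_V(\bar\sigma').
\end{equation}

Let $\rP$ be a kinetic path measure of finite entropy from $\bar\mu$ to $\bar\nu$. Its marginals at the times $ih$ are admissible, by Lemma \ref{lem:flow}. Sum the left inequality in \eqref{onestep} over the $n$ windows and discard the intermediate terms $H_V$. Using \eqref{super} for $\rP$ and \eqref{sub} for $\cA^o$, we get $(\gamma/\lambda)\widetilde\cA\lesssim A(\rP)$.

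Conversely, let $\rP^o$ be an overdamped path measure of finite entropy from $\mu$ to $\nu$ on $[0,T/\lambda]$, with marginals $\mu_i$ at the times $i\tau$. Put $\bar\mu_0=\bar\mu$, $\bar\mu_n=\bar\nu$ and $\bar\mu_i=\mu_i\otimes\m_V$ for $0<i<n$. Sum the right inequality in \eqref{onestep} along this sequence. Using \eqref{sub} for $\cA^F$ and \eqref{super} for $\rP^o$, we get
\[
\cA^F_T(\bar\mu,\bar\nu)\lesssim\frac\lambda\gamma\big[A(\rP^o)+H_V(\bar\mu)+H_V(\bar\nu)\big].
\]
Taking infima proves \eqref{mainF}. Finally,
\[
\cA_T(\mu,\nu)=\inf\Big\{\cA^F_T(\bar\mu,\bar\nu)+\tfrac12[H_V(\bar\mu)+H_V(\bar\nu)]\Big\},
\]
where the infimum is over admissible $\bar\mu,\bar\nu$ with position marginals $\mu,\nu$. This gives the lower bound in \eqref{main}. The choice $\bar\mu=\mu\otimes\m_V$, $\bar\nu=\nu\otimes\m_V$ gives the upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dual}]
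By approximation in $L^2$, we may assume that $f,g$ are bounded and compactly supported. We have $-\int\log f\,\De\bar\mu=\frac12\cH(\bar\mu|f^2\m)-\frac12H(\bar\mu)$. Hence the Gibbs variational principle gives
\begin{equation}\label{gibbs}
-\log\langle f,P_Tg\rangle=\inf_{\bar\mu,\bar\nu}\Big\{\cA^F_T(\bar\mu,\bar\nu)+\tfrac12\cH(\bar\mu|f^2\m)+\tfrac12\cH(\bar\nu|g^2\m)\Big\}.
\end{equation}
Only compactly supported measures of finite entropy contribute, and these are admissible.

Now consider the kernel $Q_{T/\lambda}\Pi$, under which both velocities are independent Gaussians. By the chain rule, its entropic cost is $\cC^o_{T/\lambda}(\mu,\nu)+H_V(\bar\mu)+H_V(\bar\nu)$. Indeed, the optimal choice is to draw each velocity independently, given the corresponding position. The action of this kernel is therefore $\widetilde\cA$. So \eqref{gibbs} also holds for $-\log\langle\Pi f,Q_{T/\lambda}\Pi g\rangle$, with $\widetilde\cA$ in place of $\cA^F_T$. The two penalty terms are nonnegative, since $f^2\m$ and $g^2\m$ are probability measures. As $\kappa\ge1$, \eqref{mainF} shows that the two infima are within a factor $\kappa$ of each other.
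\end{proof}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:size}]
For large $n$, Proposition \ref{prop:class} gives
\[
\cA^o_s(\mu,\nu)\le\cA^o_{s/n}(\mu,\nu)+(n-1)\,\cA^o_{s/n}(\nu,\nu)<\infty.
\]
The kinetic costs are then finite by Theorem \ref{thm:main}. If $K=0$, Proposition \ref{prop:class} holds for every $\tau$, and the first estimate follows from Theorem \ref{thm:main} and $0\le\cD_\tau\le H$. The second estimate is Proposition \ref{prop:up} with $h=T$ and $\tau=T^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tal}]
Under $T_2(\rho)$, every measure of finite entropy is admissible. Let $\tau=\min\{T/(2\lambda),1/(4K)\}$. Go from $\mu$ to $\m_X$ in time $\tau$, wait there at no cost, and then go to $\nu$. By Proposition \ref{prop:class},
\[
\cA^o_{T/\lambda}(\mu,\nu)\lesssim\big(1+(\rho\tau)^{-1}\big)[H(\mu)+H(\nu)].
\]
Theorem \ref{thm:main} gives \eqref{tal} with the stated constant. Taking product marginals gives the same inequality for $\cC_T$. Conversely, Lemma \ref{lem:flow} shows that $\W^2(\mu,\m_X)\le(4T/\gamma)\,\cC_T(\mu,\m_X)$, so either inequality implies $T_2$.

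For bounded nonzero $f,g\ge0$, choose $\bar\mu\propto f^{1/c}\m$ and $\bar\nu\propto g^{1/c}\m$. The Gibbs principle and \eqref{tal} give
\[
-\log\langle f,P_Tg\rangle\le\cC^F_T(\bar\mu,\bar\nu)-\int\log f\,\De\bar\mu-\int\log g\,\De\bar\nu\le-\log\|f\|_{1/c}-\log\|g\|_{1/c}.
\]
The general case follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spec}]
Let $\phi,\psi$ be bounded with mean zero, and let $f,g$ be the normalisations of $1+\eps\phi$ and $1+\eps\psi$. For $S=P_T$ or $S=Q_{T/\lambda}\Pi$,
\[
-\log\langle f,Sg\rangle=\tfrac{\eps^2}2\big(\|\phi\|_2^2+\|\psi\|_2^2-2\langle\phi,S\psi\rangle\big)+o(\eps^2).
\]
By \eqref{dual}, the two quadratic forms are within a factor $\kappa$ of each other. By density, this holds for all $\phi,\psi\in L^2(\m)$ of mean zero. Minimising over $\phi$ gives \eqref{form}, which is unchanged when a constant is added to $\psi$.

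Assume (a), so that $Q_{T/\lambda}\Pi$ is compact. Let $\mathbf 1_n$ be the indicator of $\{|(x,v)|>n\}$. Then $\|\mathbf 1_nQ_{T/\lambda}\Pi\|\to0$ in operator norm. The norm of a positive operator can be computed on nonnegative functions, so \eqref{dual} gives
\[
\|\mathbf 1_nP_T\|\le\|\mathbf 1_nQ_{T/\lambda}\Pi\|^{1/\kappa}\longrightarrow0.
\]
By hypoellipticity and the closed graph theorem, $P_T$ maps $L^2(\m)$ continuously into $C^1_{\mathrm{loc}}$. Hence $(1-\mathbf 1_n)P_T$ is compact, and (b) follows.

If (b) holds, then $\int_0^\infty e^{-t}P_t\,\De t$ is compact, which is (c). Finally, $\|L\phi\|_2=\|\nabla\phi\|_2$ for $\phi\in C_c^\infty(\R^d)$ regarded as a function of $x$. So the form domain of the overdamped generator embeds continuously in the domain of $L$, and (c) implies (a).
\end{proof}

\begin{remark}[Turnpike estimates]\label{rem:turnpike}
We indicate how the two bounds together give back the entropic turnpike of \cite{CCGR}. Here constants depend on $\rho,K,\gamma$. Suppose that $\m_X$ satisfies a logarithmic Sobolev inequality, so that $H(\mu Q_s)\le e^{-2\rho s}H(\mu)$ and $T_2(\rho)$ holds \cite{OV}. Fix $h,\tau$ as in \eqref{window}. By \eqref{drop}, $\cD_\tau\ge\frac12(1-e^{-\rho\tau})H$.

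Let $\rP$ solve (KSP) or (KFSP) with $T\ge3h$, let $\eta_t$ be its marginals, and put $\Psi(t)=A(\rP_{[t,T-t]})$. By \eqref{super} and \eqref{sub}, every restriction of $\rP$ is optimal between its own endpoints. For $h\le t\le(T-h)/2$, Corollary \ref{cor:tal} and Proposition \ref{prop:low} therefore give
\[
\Psi(t)\le C_1[H(\eta_t)+H(\eta_{T-t})]\le C_2[\Psi(t-h)-\Psi(t)].
\]
So $\Psi$ decays exponentially. Using Proposition \ref{prop:low} once more, we get $H(\eta_t)\le C_3e^{-c_3\min(t,T-t)}\cH(\rP|\rR)$ for all $t\in[0,T]$.
\end{remark}

\end{document}
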